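\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbf T}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\CC}{\mathcal C}
\newcommand{\tc}{\widetilde\chi}
\newcommand{\lac}{\mathrm{lac}}
\newcommand{\ov}{\mathrm{ov}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}

\title[The sharp range for iterated Fourier integrals]
{The sharp range for iterated Fourier integrals of any length with arbitrary symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

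\begin{document}

\begin{abstract}
We find the exact range of $L^p$ estimates for the $n$-linear operators with
symbols $m_1(\xi_1,\xi_2)\cdots m_{n-1}(\xi_{n-1},\xi_n)$, where $m_j$ is a
Mikhlin symbol singular along $\xi_j=\xi_{j+1}$. For $1<p_j\le\infty$, all of
these operators are bounded on $L^{p_1}\times\dots\times L^{p_n}$ if and only if
$0<1/p_j+1/p_{j+1}<3/2$ for every $j$. For $n=3$ this enlarges the range obtained
by Muscalu, Tao and Thiele and by Jung. We prove the corresponding
characterization for products of symbols singular along any family of partial
diagonals.
\end{abstract}

\maketitle

\section{Background}

A bounded function $m$ on $\R^n$ determines the $n$-linear operator
\[
T_m(f_1,\dots,f_n)(x):=\int_{\R^n}m(\xi)\prod_{j=1}^n\widehat{f_j}(\xi_j)\,
e^{2\pi ix(\xi_1+\dots+\xi_n)}\,d\xi .
\]
Throughout, $1<p_j\le\infty$ and $1/p=\sum_j1/p_j$. We call an $n$-linear
operator $T$ \emph{bounded} if $\|T(f_1,\dots,f_n)\|_p\lesssim\prod_j\|f_j\|_{p_j}$
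for Schwartz functions. For $A\subset\{1,\dots,n\}$ with $|A|\ge2$, let
$\Gamma_A\subset\R^A$ be the line spanned by $\vec1=(1,\dots,1)$. Let
$\mathfrak M_A$ be the class of smooth functions on $\R^A\setminus\Gamma_A$ with
\begin{equation}\label{mikhlin}
|\partial^\alpha m(\xi)|\le C_\alpha\dist(\xi,\Gamma_A)^{-|\alpha|}
\quad\text{for all }\alpha .
\end{equation}

The model example is $1_{\xi_1<\xi_2}$, the symbol of the bilinear Hilbert
transform, which was treated by Lacey and Thiele \cite{LT1,LT2}. Gilbert and
Nahmod \cite{GN} and Muscalu, Tao and Thiele \cite{MTT1} extended their estimates
to general symbols.

\begin{theorem}[\cite{MTT1}]\label{one}
If $m\in\mathfrak M_{\{1,\dots,n\}}$ and $0<1/p<n-1/2$, then $T_m$ is bounded.
\end{theorem}

For $n=2$, examples of Lacey \cite{L} and of Culiuc, Di Plinio and Ou \cite{CDO}
show that this class has no estimates with $p<2/3$. Weak-type estimates at
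$p=2/3$ were recently proved by Di Plinio \cite{DP} and, for the bilinear Hilbert
transform, also by Hu \cite{Hu}.

The iterated Fourier integrals, with symbols $1_{\xi_1<\dots<\xi_n}$, occur in
the study of AKNS systems. For $n\ge3$ they are singular along several
hyperplanes, and Theorem \ref{one} does not apply. Muscalu, Tao and Thiele
\cite{MTT2} bounded the trilinear one, the Biest, in an open polytope $\mathbf D$.
Jung obtained the same range for arbitrary symbols.

\begin{theorem}[\cite{J}]\label{jung}
If $m_1\in\mathfrak M_{\{1,2\}}$ and $m_2\in\mathfrak M_{\{2,3\}}$, then
$T_{m_1m_2}$ is bounded whenever $(1/p_1,1/p_2,1/p_3,1-1/p)\in\mathbf D$.
\end{theorem}

The polytope $\mathbf D$ lies in the interior of the convex hull of twelve points
listed in \cite[Section 2]{J}. Each of them satisfies
$2\alpha_1-\alpha_2+2\alpha_3\le7/2$, so Theorem \ref{jung} requires
\begin{equation}\label{facet}
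\frac2{p_1}-\frac1{p_2}+\frac2{p_3}<\frac72 .
\end{equation}

For general $n$, Muscalu, Tao and Thiele \cite{MTT4} proved that the operator
with symbol $1_{\xi_1<\dots<\xi_n}$ maps $L^2\times\dots\times L^2$ into
$L^{2/n}$. Further exponents follow from the variational estimates of Do, Muscalu
and Thiele \cite{DMT} together with Lyons' theory of rough paths. Both arguments
use the particular form of the symbol. Degenerate and anisotropic relatives of
the Biest are studied in \cite{K} and \cite{BBL}.

\section{Statement of Results}

Our main result gives the whole range, for every length and arbitrary symbols.

\begin{theorem}\label{chain}
Let $n\ge2$. The operator with symbol
$m_1(\xi_1,\xi_2)\cdots m_{n-1}(\xi_{n-1},\xi_n)$ is bounded for every choice of
$m_j\in\mathfrak M_{\{j,j+1\}}$ if and only if
\[
0<\frac1{p_j}+\frac1{p_{j+1}}<\frac32\qquad\text{for }j=1,\dots,n-1 .
\]
\end{theorem}

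In particular, the restriction \eqref{facet} is unnecessary. For instance,
$T_{m_1m_2}$ maps $L^q\times L^\infty\times L^q$ into $L^{q/2}$ for all
$1<q<\infty$, whereas \eqref{facet} forces $q>8/7$. To our knowledge this is new
even for the Biest. For every $n$ we obtain
$L^q\times\dots\times L^q\to L^{q/n}$ when $4/3<q<\infty$.

The proof does not use the linear order of the variables. Let $\HH$ be any family
of subsets of $\{1,\dots,n\}$, each with at least two elements. Call a nonempty
set $S$ \emph{connected} if it cannot be split into two nonempty parts so that
every $A\in\HH$ with $A\subset S$ lies in one part. Singletons are connected. For
$\gamma\in\R^n$ write
\[
\gamma_S:=\sum_{j\in S}\gamma_j,\qquad \frac1{p_S}:=\sum_{j\in S}\frac1{p_j}.
\]
Given $m_A\in\mathfrak M_A$ for $A\in\HH$, consider
\begin{equation}\label{op}
T(f_1,\dots,f_n)(x):=\int_{\R^n}\prod_{A\in\HH}m_A(\xi_A)
\prod_{j=1}^n\widehat{f_j}(\xi_j)\,e^{2\pi ix\,\gamma\cdot\xi}\,d\xi,
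\qquad \xi_A:=(\xi_j)_{j\in A}.
\end{equation}

\begin{theorem}\label{main}
Suppose that $\gamma_S\ne0$ for every connected $S$. Then \eqref{op} is bounded
for every choice of $m_A\in\mathfrak M_A$ if and only if
\begin{equation}\label{range}
0<\frac1{p_A}<|A|-\frac12\qquad\text{for every }A\in\HH .
\end{equation}
In that case the bound depends on the symbols only through finitely many of the
constants in \eqref{mikhlin}.
\end{theorem}

Thus the product is bounded exactly where all of its factors are. Theorem
\ref{chain} is the case $\gamma=\vec1$, $\HH=\{\{j,j+1\}:1\le j<n\}$. The
hypothesis on $\gamma$ holds automatically for $\gamma=\vec1$. It cannot simply
be omitted, since the iterated integral with $\gamma=(1,-1,1)$ has no $L^p$
estimates \cite{MTT3}. The necessity of \eqref{range} concerns the class of
symbols. We do not decide whether the bilinear Hilbert transform itself is
bounded below $2/3$, and we do not treat weak-type endpoints.

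We argue by induction on connected sets. The time-frequency coefficients of a
function in $L^{p_j}$ are, roughly, $\ell^q$-summable over trees when
$1/q<\min(1/2,1/p_j')$. We show that the coefficients of a connected group of two
or more functions are summable for every $q>2$, however small $p_S$ is. Hence
grouping creates no new restriction. The reason is that a truncated sum of wave
packets has its coefficients, up to tails, on the same trees as the packets
themselves. We record this information in atomic decompositions, which can be
multiplied and added, and no multilinear interpolation is needed.

Several ingredients are borrowed. The grouping of nearby frequencies follows
\cite{MTT4}, and the Taylor expansion in Section \ref{disc} is Jung's \cite{J}.
Decoupling a scale constraint on a lacunary tree, and comparing a truncated sum
with its complement, are ideas of \cite{MTT2}. Section \ref{known} is a version
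of the standard size and energy estimates \cite{LT2,MTT1,DT} and of their
localized forms \cite{DO,U,BM}. Our atoms are modelled on those of tent spaces
\cite{CMS}. We prove all of these ingredients in the form that we use.

\section{Atomic Majorants}

In this section we reduce the sufficiency of \eqref{range} to Theorem \ref{emb}.
Until Section \ref{nec} we assume \eqref{range}. Put
\[
\kappa:=\max_{S\text{ connected}}|\gamma_S|^{-1}\sum_{j\in S}|\gamma_j|,
\qquad\rho:=2n+\kappa .
\]
Implicit constants may depend on $n$, $\gamma$, exponents, orders of smoothness
and decay, the window defined below, and finitely many symbol constants. They
never depend on sets of tiles.

Let $\MM$ be the uncentered maximal operator and $\MM_qf:=(\MM|f|^q)^{1/q}$. For
an interval $I$ with center $x_I$, let $\tc_I(x):=(1+\dist(x,I)/|I|)^{-1}$. We
often use the elementary bound
\begin{equation}\label{conv}
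\frac1{|I|}\int\tc_I^M\tc_J^M\lesssim\inf_I\tc_J^M
\qquad(M\ge2,\ |I|\lesssim|J|).
\end{equation}

A \emph{tile} is a pair $P=(I_P,\eta_P)$, where $I_P$ is a dyadic interval and
$\eta_P\in\ell_P\Z$, with $\ell_P:=|I_P|^{-1}$. It lies \emph{over} $K$ if
$I_P\subset K$. For $\xi\in\R$ and $t\in\Z$ we write
\[
\omega_P:=[\eta_P-\rho\ell_P,\eta_P+\rho\ell_P],\qquad
u_\xi(P):=\frac{\eta_P-\xi}{\ell_P},\qquad P+t:=(I_P,\eta_P+t\ell_P).
\]

\begin{definition}
A \emph{window} is a compact interval $W\supset[-8\rho,8\rho]$. The
\emph{$W$-tree} with dyadic top $I_\T$ and frequency $\xi_\T\in\R$ is
\[
\T=\T(I_\T,\xi_\T):=\{P:I_P\subset I_\T,\ u_{\xi_\T}(P)\in W\}.
\]
Let $\T^\pm:=\{P\in\T:\pm u_{\xi_\T}(P)\ge4\rho\}$, $\T^\lac:=\T^+\cup\T^-$ and
$\T^\ov:=\T\setminus\T^\lac$. A \emph{forest over $K$} is a finite list $\F$ of
trees with tops in $K$. Its counting function is
$N_\F:=\sum_{\T\in\F}1_{I_\T}$. For a function $a$ on tiles,
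\[
\size(a):=\sup_\T\Big(\frac1{|I_\T|}\sum_{P\in\T^\lac}|I_P||a(P)|^2\Big)^{1/2}.
\]
\end{definition}

A tree contains $O(1)$ tiles with any given interval. Every tile $P$ is in the
lacunary part of a tree with top $I_P$, so $\sup|a|\le\size(a)$. With
$\|W\|:=\max_{u\in W}|u|$ and $C_W:=2+\|W\|/\rho$, the triangle inequality gives
\begin{equation}\label{core}
u_\xi(P)\in W,\quad\ell_Q\ge C_W\ell_P,\quad\omega_P\cap\omega_Q\ne\emptyset
\quad\Longrightarrow\quad|u_\xi(Q)|\le2\rho .
\end{equation}

\begin{definition}
Fix a window and $\beta>0$. A \emph{$\beta$-atom} on a dyadic interval $K$ is a
function $a\ge0$ on tiles such that, for some $N\ge1$, it is supported in a
forest over $K$ with $N_\F\le N$ and satisfies $\size(a)\le N^{-\beta}$. We write
$a\prec H$ if there are countably many $\beta$-atoms $a_\nu$ on intervals
$K_\nu$, and numbers $\lambda_\nu\ge0$, with
\[
a\le\sum_\nu\lambda_\nu a_\nu,\qquad\sum_\nu\lambda_\nu1_{K_\nu}\le H .
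\]
\end{definition}

Relations $a_i\prec H_i$ may be summed. If $a\prec H$, then $a(P)\le H$ on $I_P$.
Also, the restriction of $a$ to the tiles over a dyadic $K$ is then $\prec H1_K$,
as one sees by replacing each top $I_\T$ by $I_\T\cap K$.

\begin{lemma}\label{forest}
If $a\ge0$ is supported in a forest $\F$, then $a\prec C\size(a)N_\F^\beta$.
\end{lemma}

\begin{proof}
Let $\size(a)=1$ and $N(I):=\#\{\T\in\F:I_\T\supset I\}$. For $k\ge0$, let $K$ be
a maximal dyadic interval with $N(K)\ge2^k$. The tiles of $\F$ over $K$ with
$2^k\le N(I_P)<2^{k+1}$ are covered by the trees $\T(I_\T\cap K,\xi_\T)$ with
$N(I_\T)<2^{k+1}$. Considering the smallest such $I_\T$ through a given point, we
see that these trees have counting function less than $2^{k+1}$. So this part of
$a$ is $2^{(k+1)\beta}$ times an atom on $K$. Finally,
$\sum_k2^{k\beta}1_{\{N_\F\ge2^k\}}\lesssim N_\F^\beta$.
\end{proof}

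The next lemma is familiar from the theory of Hardy spaces; compare \cite{GK}.

\begin{lemma}\label{mol}
Let $0<q<s<\infty$ and $s>1$. If $\lambda_\nu\ge0$, $H_\nu\ge0$ and
$\|\tc_{K_\nu}^{-s/q}H_\nu\|_s\le|K_\nu|^{1/s}$, then
$\|\sum_\nu\lambda_\nu H_\nu\|_q\lesssim\|\sum_\nu\lambda_\nu1_{K_\nu}\|_q$.
\end{lemma}

\begin{proof}
Put $F:=\sum\lambda_\nu1_{K_\nu}$ and $G:=\sum\lambda_\nu H_\nu$, and fix $v$
with $\max(1,q)<v<s$. By splitting $H_\nu$ into dyadic annuli around $K_\nu$, it
suffices to prove $\|G\|_q\lesssim D^{v/q}\|F\|_q$ when $D\ge1$, each $H_\nu$ is
supported in $DK_\nu$, and $\|H_\nu\|_s\le|K_\nu|^{1/s}$.

H\"older's inequality gives $\int H_\nu|h|\le D\int_{K_\nu}\MM_{s'}h$. Since
$v'>s'$, duality gives
$\|\sum\lambda_\nu H_\nu\|_v\lesssim D\|\sum\lambda_\nu1_{K_\nu}\|_v$ for every
subfamily. Fix $t>0$. Dyadic intervals are nested, so the indices with
$K_\nu\not\subset\{F>t\}$ satisfy $\sum\lambda_\nu1_{K_\nu}\le\min(F,t)$. For the
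other indices, $H_\nu$ is supported in $\{\MM1_{\{F>t\}}\ge1/D\}$. Hence
\[
|\{G>t\}|\lesssim D|\{F>t\}|+D^vt^{-v}\|\min(F,t)\|_v^v .
\]
Multiply by $t^{q-1}$ and integrate in $t$.
\end{proof}

Fix Schwartz functions with $\|f_j\|_{p_j}=1$. For connected $S$ and bounded
$\phi$ on $\R^S$, let
\[
T_S[\phi](x):=\int_{\R^S}\phi(\xi)\prod_{A\in\HH,\,A\subset S}m_A(\xi_A)
\prod_{j\in S}\widehat{f_j}(\xi_j)e^{2\pi ix\gamma_j\xi_j}\,d\xi .
\]
A \emph{bump of order $d$} for $P$ is a $C^d$ function $\phi$, supported in the
cube $(\omega_P)^S$, with $|\partial^\alpha\phi|\le\ell_P^{-|\alpha|}$ for
$|\alpha|\le d$. Taking the supremum over all such bumps, we define the finite
numbers
\[
a_S^d(P):=\sup_\phi\sup_{x\in I_P}|T_S[\phi](x)| .
\]
Let $\beta^*(\{j\}):=\min(1/2,1-1/p_j)$, and let $\beta^*(S):=1/2$ if $|S|\ge2$.

\begin{theorem}\label{emb}
Let $S$ be connected, $p_S<\infty$ and $0<\beta<\beta^*(S)$. There are $d$ and
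$B$ with the following property. For every window $W\supset[-B,B]$ and every
finite set $\PP$ of tiles, there is a function $H$ with
\[
a_S^d1_\PP\prec H,\qquad\|H\|_{p_S}\lesssim1 .
\]
\end{theorem}

This implies the sufficiency in Theorem \ref{main}. Indeed, \eqref{op} is the
product of the functions $T_S[1]$ over the maximal connected sets $S$. By
H\"older's inequality it is enough to show that $\|T_S[1]\|_{p_S}\lesssim1$. This
is trivial for a singleton. Otherwise $S$ contains a member of $\HH$, so
$p_S<\infty$. Take a smooth $\phi$ supported in $[-1,1]^S$ with $\phi(0)=1$.
Apply Theorem \ref{emb} to the tiles $(I,0)$ with $|I|=2^{-k}$ and
$I\subset[-2^k,2^k)$. On this interval we get
$|T_S[\phi(2^{-k}\cdot)]|\lesssim H$. Now let $k\to\infty$ and use Fatou's lemma.

\section{Discretization}\label{disc}

Fix a connected $S$ with $|S|\ge2$. We shall bound $a_S^d$ in terms of the
coefficients of smaller sets. For $\xi\in\R^S$ write
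$\bar\xi:=\gamma_S^{-1}\sum_{j\in S}\gamma_j\xi_j$.

Choose smooth $\vartheta,\chi\ge0$, supported in $[1/2,2]$ and $[-1,1]$
respectively, with $\sum_{k\in\Z}\vartheta(2^kt)=1$ for $t>0$ and
$\sum_{k\in\Z}\chi(t-k)=1$. Let $C_0>2\sqrt n\,\rho$ be a large constant. For
$\ell\in2^\Z$, $\eta\in\ell\Z$ and $\tau\in\Z^S$ with $0\le\bar\tau<1$, set
\[
\Psi_{\ell,\eta,\tau}(\xi):=\vartheta\Big(\frac{\dist(\xi,\Gamma_S)}{C_0\ell}\Big)
\prod_{j\in S}\chi\Big(\frac{\xi_j-\eta}\ell-\tau_j\Big).
\]
These functions sum to $1$ off $\Gamma_S$. They vanish identically unless $\tau$
belongs to a finite set $\mathcal Z$, whose elements satisfy
\begin{equation}\label{diam}
\max_{i,j}|\tau_i-\tau_j|\ge\frac{C_0}{2\sqrt n}-1 .
\end{equation}

Fix $\tau\in\mathcal Z$. Call $A\in\HH$ \emph{short} if $A\subset S$ and
$|\tau_i-\tau_j|\le2$ for all $i,j\in A$. The \emph{clusters} $S_1,\dots,S_r$ are
the classes of the equivalence relation on $S$ generated by lying in a common
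short set. Each cluster is connected. Let $t_i$ be one of the values of $\tau$ on
$S_i$. Then $|\tau_j-t_i|\le2(n-1)$ for $j\in S_i$.

\begin{lemma}\label{two}
If $C_0$ is large enough, then $r\ge2$, and for every $u\in\R$ at least two of
the numbers $u,u+t_1,\dots,u+t_r$ have modulus at least $4\rho$.
\end{lemma}

\begin{proof}
With constants independent of $C_0$,
\[
\sum_{i=1}^r\gamma_{S_i}(u+t_i)-\gamma_Su=\gamma_S\bar\tau+O(1)=O(1).
\]
None of the coefficients vanishes. So if all but at most one of the $r+1$ numbers
have modulus less than $4\rho$, then all of them are $O(1)$. This contradicts
\eqref{diam}, and so does $r=1$.
\end{proof}

We fix such a $C_0$. Suppose that orders $d_1,\dots,d_r$ have been chosen for
each $\tau$. Put $d':=\sum_id_i$ and
\begin{equation}\label{ctau}
c_\tau(Q):=\prod_{i=1}^ra_{S_i}^{d_i}(Q+t_i).
\end{equation}

\begin{lemma}\label{tensor}
Let $d>d'+n$ and let $Q$ be a tile. Suppose that $\Psi\in C^d$ is supported in
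the support of $\Psi_{\ell_Q,\eta_Q,\tau}$ and that
$|\partial^\alpha\Psi|\le\ell_Q^{-|\alpha|}$ for $|\alpha|\le d$. Then
\[
|T_S[\Psi](x)|\lesssim c_\tau(Q)\tc_{I_Q}(x)^{-d'}\qquad(x\in\R).
\]
\end{lemma}

\begin{proof}
Write $\ell=\ell_Q$. If $A\in\HH$ lies in $S$ but in no cluster, then it is not
short, so $\dist(\xi_A,\Gamma_A)\gtrsim\ell$ on the support of $\Psi$. Let
$\Psi'$ be the product of $\Psi$ and all these $m_A$. Integration by parts gives
$|\widehat{\Psi'}(y)|\lesssim\ell^{|S|}(1+\ell|y|)^{-d}$.

On the support of $\Psi$ we have $|\xi_j-\eta_Q-t_i\ell|\le(2n-1)\ell$ for
$j\in S_i$. So there is a smooth cutoff $\chi_i(\xi_{S_i})$ at scale $\ell$,
supported in $(\omega_{Q+t_i})^{S_i}$, which equals $1$ there. Fix $x_0\in I_Q$
and set
\[
\phi_{i,y}(\xi_{S_i}):=\chi_i(\xi_{S_i})\prod_{j\in S_i}
e^{2\pi\sqrt{-1}\,(y_j+(x-x_0)\gamma_j)\xi_j}.
\]
Fourier inversion yields
$T_S[\Psi](x)=\int\widehat{\Psi'}(y)\prod_iT_{S_i}[\phi_{i,y}](x_0)\,dy$. Each
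$\phi_{i,y}$ is $O((1+\ell|y|+\ell|x-x_0|)^{d_i})$ times a bump of order $d_i$
for $Q+t_i$. The lemma follows on integrating in $y$.
\end{proof}

Given $\gamma_*\ne0$, a \emph{wave packet of order $M$} for $P$ is a function
$\phi_P$ with Fourier support in $\gamma_*\omega_P$ and
$|\phi_P|\le|I_P|^{-1}\tc_{I_P}^M$. For $c\ge0$ define
\[
Rc(P):=\sum_{Q:\ I_Q\supset I_P,\ |\eta_Q-\eta_P|\le\rho^2\ell_P}
\frac{\ell_Q}{\ell_P}\,c(Q).
\]

\begin{proposition}\label{model}
Let $\gamma_*=\gamma_S$, let $d\ge M\ge2$, and assume $d>d'+n$ for all $\tau$.
For each finite $\PP$ there are a finite set $\QQ$ of tiles, wave packets
$\phi_P$ of order $M$, and functions $\Phi_Q^\tau$ with Fourier support in
$\gamma_*\omega_Q$ and $|\Phi_Q^\tau|\le c_\tau(Q)\tc_{I_Q}^M$, such that
\[
a_S^d(P)\lesssim\sum_{\tau\in\mathcal Z}\bigg(\Big|
\sum_{Q\in\QQ,\ \ell_Q<\ell_P}\langle\Phi_Q^\tau,\phi_P\rangle\Big|
+R(c_\tau1_\QQ)(P)\bigg)\qquad(P\in\PP).
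\]
\end{proposition}

\begin{proof}
For $P\in\PP$ choose a bump $\phi$ and a point $y_P\in I_P$ with
$a_S^d(P)\le2|T_S[\phi](y_P)|$. On the support of $\phi$ we have
$\dist(\xi,\Gamma_S)\le\sqrt n\,\rho\ell_P$. Hence
$\phi\Psi_{\ell,\eta,\tau}=0$ unless $\ell<\ell_P$. Let
$\psi(u):=\phi(u\vec1)$ and $E(\xi):=\phi(\xi)-\psi(\bar\xi)$. Then
\begin{equation}\label{taylor}
T_S[\phi]=\sum_\tau\sum_{\ell<\ell_P}\sum_\eta
\big(T_S[\psi(\bar\xi)\Psi_{\ell,\eta,\tau}]+T_S[E\Psi_{\ell,\eta,\tau}]\big).
\end{equation}
All series in this proof converge absolutely, because $\widehat{f_j}\in L^1$.

On the support of $\Psi_{\ell,\eta,\tau}$ we have
$|\xi-\bar\xi\vec1|\lesssim\ell$ and $|\bar\xi-\eta|\le(\kappa+1)\ell$. Therefore
$|\partial^\alpha E|\lesssim(\ell/\ell_P)\ell^{-|\alpha|}$ there, for
$|\alpha|\le d$. Moreover $E(\xi)\ne0$ forces
$|\bar\xi-\eta_P|\le\kappa\rho\ell_P$, so only terms with
$|\eta-\eta_P|\le\rho^2\ell_P$ occur. Apply Lemma \ref{tensor} to the tile
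$Q=(J,\eta)$ with $J\supset I_P$ and $|J|=1/\ell$. It bounds the second term of
\eqref{taylor} at $y_P$ by $C(\ell_Q/\ell_P)c_\tau(Q)$.

The first term of \eqref{taylor} is the convolution of
$T_S[\Psi_{\ell,\eta,\tau}]$ with the function whose Fourier transform is
$\psi(\cdot/\gamma_S)$. Its value at $y_P$ is therefore
$C\langle T_S[\Psi_{\ell,\eta,\tau}],\phi_P\rangle$ for a wave packet $\phi_P$ of
order $d$. Take a Schwartz function $\zeta$ with $\widehat\zeta(0)=1$ and
$\widehat\zeta(t)=0$ for $|t|\ge\min(|\gamma_S|,1/2)$. Then
$\sum_{k\in\Z}\zeta(x-k)=1$. So $T_S[\Psi_{\ell,\eta,\tau}]$ is the sum, over the
tiles $Q=(J,\eta)$ with $|J|=1/\ell$, of
\[
C\Phi_Q^\tau(x):=T_S[\Psi_{\ell,\eta,\tau}](x)\,\zeta\big((x-x_J)/|J|\big).
\]
The Fourier support lies in $\gamma_S\omega_Q$ because $\kappa+2\le\rho$, and
Lemma \ref{tensor} gives the pointwise bound for a suitable $C$.

Finally, take $\QQ$ so large that truncating these series costs at most
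$a_S^d(P)/4$ for each $P\in\PP$ with $a_S^d(P)>0$.
\end{proof}

\section{Remainder Term}

The term $Rc$ is controlled in the Carleson norm
\[
\|c\|_\CC:=\sup_{I\text{ dyadic}}\Big(\frac1{|I|}\sum_{I_P\subset I}
|I_P||c(P)|^2\Big)^{1/2},
\]
which dominates the size. We prove this for a slightly larger operator. For
$L\ge1$ let
\[
R_Lc(P):=\sum_{Q:\ \ell_Q\le L\ell_P,\ |\eta_Q-\eta_P|\le L\ell_P}
\frac{\ell_Q}{\ell_P}\,c(Q)\inf_{I_P}\tc_{I_Q}^2 ,
\]
so that $Rc\le R_{\rho^2}c$.

\begin{lemma}\label{rem}
For $c\ge0$ we have $\|R_Lc\|_\CC\lesssim_L\|c\|_\CC$.
\end{lemma}

\begin{proof}
Let $\|c\|_\CC=1$, and let $b_k(P)$ be the part of the sum with
$\ell_Q=2^{-k}\ell_P$, where $k\ge-\log_2L$. It involves $O(2^k)$ frequencies
$\eta_Q$ for each $I_Q$. By Cauchy--Schwarz,
$b_k(P)^2\lesssim2^{-k}\sum_Qc(Q)^2\inf_{I_P}\tc_{I_Q}^2$, with the same range of
$Q$. Given $Q$ and $I_P$, only $O(1)$ frequencies $\eta_P$ occur. Hence
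\[
\sum_{I_P\subset I}|I_P|b_k(P)^2\lesssim
2^{-k}\sum_{|I_Q|\le2^k|I|}c(Q)^2\int_I\tc_{I_Q}^2 .
\]
If $I_Q\subset I+\nu|I|$ with $\nu\in\Z$, the integral is
$O(|I_Q|(1+|\nu|)^{-2})$. So these tiles contribute $O(|I|)$ to the last sum.
Each of the at most $|k|$ larger scales also contributes $O(|I|)$, since
$\sum_\eta c(J,\eta)^2\le1$ for every $J$. Thus
$\|b_k\|_\CC^2\lesssim2^{-k}(1+|k|)$, and we sum in $k$.
\end{proof}

\section{Tile Norms and Estimates for One Function}\label{known}

Fix a window $W$, a number $\gamma_*\ne0$, a finite set $\PP$, and wave packets
$\phi_P$ of order $10$ for $P\in\PP$. All sums in this section are over $\PP$.
Write
\[
a_f(P):=|\langle f,\phi_P\rangle|1_\PP(P),\qquad
w_I(x):=1+\Big(\frac{x-x_I}{|I|}\Big)^2.
\]
Multiplication by a polynomial does not enlarge Fourier supports. So if
$I_P\subset I$, then $w_I\phi_P$ is a bounded multiple of a wave packet of order
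$8$, and $\langle f,\phi_P\rangle=\langle f/w_I,w_I\phi_P\rangle$. For packets of
order at least $8$, Schur's test and \eqref{conv} give
\begin{equation}\label{schur}
\sum_{C_W^{-1}\le\ell_P/\ell_{P'}\le C_W}|I_P||I_{P'}|\,
|z(P)z(P')\langle\phi_P,\phi_{P'}\rangle|\lesssim\sum_P|I_P||z(P)|^2 .
\end{equation}

\begin{lemma}\label{sizelem}
For every tree $\T$,
\begin{equation}\label{treeL2}
\sum_{P\in\T^\lac}|I_P|a_f(P)^2\lesssim\|f/w_{I_\T}\|_2^2 .
\end{equation}
Moreover, $\size(a_f)\lesssim\lambda:=\sup_{P\in\PP}\inf_{I_P}\MM f$.
\end{lemma}

\begin{proof}
By \eqref{core}, two tiles of $\T^\lac$ with intersecting $\omega_P$ have
comparable scales. So \eqref{schur} and duality give Bessel's inequality on
$\T^\lac$ for the packets $\psi_P:=w_{I_\T}\phi_P$. This proves \eqref{treeL2}.

For the second claim we may assume that $\PP\subset\T^\lac$ is nonempty and,
after a modulation, that $\xi_\T=0$. Then $\psi_P$ has frequencies $O(\ell_P)$,
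whence $|\psi_P'|\lesssim|I_P|^{-2}\tc_{I_P}^8$. The function $F:=f/w_{I_\T}$
satisfies $\|F\|_1\lesssim\lambda|I_\T|$. Let $F=g+\sum_Jb_J$ be its
Calder\'on--Zygmund decomposition at height $3\lambda$, and put $b:=\sum_Jb_J$.
Since $\|g\|_2^2\lesssim\lambda^2|I_\T|$, Bessel's inequality handles $g$.

We have $\inf_{3J}\MM f>\lambda$. So a tile with $|I_P|<|J|$ has $I_P$ disjoint
from $3J$. We use the decay of $\psi_P$ for these tiles and the mean zero of
$b_J$ for the others. This gives
$\sum_P|I_P||\langle b_J,\psi_P\rangle|\lesssim\|b_J\|_1$. Also
$|\langle b,\psi_P\rangle|\le a_f(P)+|\langle g,\psi_P\rangle|\lesssim\lambda$.
Hence
$\sum_P|I_P||\langle b,\psi_P\rangle|^2\lesssim\lambda\|F\|_1\lesssim\lambda^2|I_\T|$.
\end{proof}

\begin{lemma}\label{select}
Let $\PP$ lie over $K$, let $a\ge0$ be supported in $\PP$, and let $\sigma>0$.
There are forests $\F^\pm$ over $K$ and pairwise disjoint sets
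$U_\T\subset\PP\cap\T^\pm$, for $\T\in\F^\pm$, with the following properties.
\begin{enumerate}
\item $\sum_{P\in U_\T}|I_P|a(P)^2>\sigma^2|I_\T|$ for each $\T$.
\item The restriction of $a$ to the tiles outside both forests has size at most
$2\sigma$.
\item If $\F\subset\F^+$ or $\F\subset\F^-$, if $z$ is supported in
$\bigcup_{\T\in\F}U_\T$, and if $\psi_P$ are wave packets of order $8$, then
\[
\Big\|\sum_P|I_P|z(P)\psi_P\Big\|_2^2\lesssim\size(z)^2\sum_{\T\in\F}|I_\T| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the trees $\T$ over $K$ for which the set $U_\T$ of remaining tiles of
$\T^+$ satisfies (1). Select one with $\xi_\T$ maximal and remove all tiles of
$\T$. The maximum is attained, because $\PP$ is finite and $\T^+$ is defined by
closed conditions on $\xi_\T$. Repeat as long as possible to obtain $\F^+$. Then
construct $\F^-$ in the same way from $\T^-$, with $\xi_\T$ minimal. This gives
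(1) and (2).

We prove (3) for $\F\subset\F^+$; the other case is symmetric. For
$\T,\T'\in\F$,
\begin{equation}\label{strong}
P'\in U_{\T'},\quad|u_{\xi_\T}(P')|\le3\rho\quad\Longrightarrow\quad
I_{P'}\not\subset I_\T .
\end{equation}
Indeed, the hypotheses give $\xi_{\T'}<\xi_\T$. So $\T$ was selected first, and
$P'$ cannot belong to it.

Let $V_\T$ be the set of $P'\in\bigcup_{\T'\in\F}U_{\T'}$ with
$|u_{\xi_\T}(P')|\le2\rho$. The intervals of the tiles in $V_\T$ have bounded
overlap. Otherwise there would be $P',P''\in V_\T$ with $I_{P''}\subset I_{P'}$
and $\ell_{P''}\ge C_W\ell_{P'}$. If $P'\in U_{\T'}$, then
\[
|\eta_{P''}-\xi_{\T'}|\le2\rho\ell_{P''}+(2\rho+\|W\|)\ell_{P'}\le3\rho\ell_{P''},
\]
which contradicts \eqref{strong} for the tree $\T'$.

Now let $\size(z)=1$ and expand the square. Pairs of comparable scale are handled
by \eqref{schur}. If $P\in U_\T$, $\ell_{P'}>C_W\ell_P$ and
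$\langle\psi_P,\psi_{P'}\rangle\ne0$, then $P'\in V_\T$ by \eqref{core}, and
$I_{P'}\cap I_\T=\emptyset$ by \eqref{strong}. By \eqref{conv} and the bounded
overlap, these pairs contribute at most
\[
C\sum_{\T\in\F}\sum_{P\in U_\T}\int_{\R\setminus I_\T}\tc_{I_P}^8
\lesssim\sum_{\T\in\F}|I_\T| .\qedhere
\]
\end{proof}

We say that $G\ge0$ is \emph{adapted to $K$} if it is supported in $K$ and
$\|G\|_s\lesssim_s|K|^{1/s}$ for every $s<\infty$.

\begin{proposition}\label{single}
\begin{enumerate}
\item Let $1<q\le2$ and $0<\beta<1/q'$. If $\PP$ lies over $K$ and
$\inf_{I_P}\MM_qf\le1$ for all $P\in\PP$, then $a_f\prec G$ with $G$ adapted to
$K$.
\item Let $0<\beta<1/2$. If $a\ge0$ is finitely supported over $K$ and
$\|a\|_\CC\le1$, then $a\prec G$ with $G$ adapted to $K$.
\item Let $1<s<\infty$ and $0<\beta<\min(1/2,1/s')$. Then $a_f\prec H$ with
$\|H\|_s\lesssim\|f\|_s$.
\end{enumerate}
\end{proposition}

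\begin{proof}
In (1) put $a=a_f$, and in (2) put $q=2$. In both cases $\size(a)\le C$. Let
$\sigma_k:=C2^{-k}$. Apply Lemma \ref{select} to the remaining tiles with
$\sigma=\sigma_k/4$, for $k=0,1,\dots$ in turn. We obtain $a=\sum_ka_k$, where
$\size(a_k)\le\sigma_k$ and $a_k$ is supported in the forest $\F_k$ selected at
step $k$. We claim that
\begin{equation}\label{pack}
\sum_{\T\in\F_k,\ I_\T\subset I}|I_\T|\lesssim\sigma_k^{-q'}|I|
\qquad\text{for every dyadic }I .
\end{equation}
The dyadic John--Nirenberg inequality then gives
$\|N_{\F_k}^\beta\|_s\lesssim_s\sigma_k^{-\beta q'}|K|^{1/s}$. By Lemma
\ref{forest} we can take $G=C\sum_k\sigma_kN_{\F_k}^\beta$, since $\beta q'<1$.

In case (2), \eqref{pack} follows because the sets $U_\T$ are disjoint. In case
(1), write $f=f'+f''$ with $f'=f1_{\{|f|\le\Lambda\}}$ and
$\Lambda^{1-q}=\delta\sigma_k$. Since $\MM f''\le\Lambda^{1-q}(\MM_qf)^q$, Lemma
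\ref{sizelem} gives $\size(a_{f''})\le\sigma_k/8$ for a small constant $\delta$.
Let $\F$ consist of the trees in \eqref{pack} of one sign. We may assume it is
nonempty. Let $\Sigma:=\sum_\F|I_\T|$, and let $z(P):=\langle f',\phi_P\rangle$
on $\bigcup_\F U_\T$. Then $\size(z)\le2\sigma_k$, and Lemma \ref{select} yields
\[
\sigma_k^2\Sigma\lesssim\sum_P|I_P||z(P)|^2
=\Big\langle\frac{f'}{w_I},\sum_P|I_P|z(P)w_I\phi_P\Big\rangle
\lesssim\|f'/w_I\|_2\,\sigma_k\Sigma^{1/2}.
\]
As $I$ contains some $I_P$, we have $\|f'/w_I\|_2^2\lesssim\Lambda^{2-q}|I|$. So
$\Sigma\lesssim\sigma_k^{-2}\Lambda^{2-q}|I|\sim\sigma_k^{-q'}|I|$.

For (3), choose $q\in(1,2]$ with $q<s$ and $\beta<1/q'$. The tiles with
$2^k<\inf_{I_P}\MM_qf\le2^{k+1}$ lie over the maximal dyadic intervals $K$ in
$\{\MM_qf>2^k\}$. By (1), $a_f\prec H:=\sum_{k,K}2^{k+1}G_{k,K}$ with $G_{k,K}$
adapted to $K$. Lemma \ref{mol} gives
$\|H\|_s\lesssim\|\sum_{k,K}2^k1_K\|_s\lesssim\|\MM_qf\|_s\lesssim\|f\|_s$.
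\end{proof}

\section{Estimates for the Truncated Sums}

This section contains the main step. Fix a window $W$ and put $W':=\frac32W$. We
use $W$-trees for the tiles $P$ and $W'$-trees for the tiles $Q$.

\begin{definition}
A \emph{$\theta$-block} on $K$ is a finitely supported function $c\ge0$ with the
following properties, for some $N\ge1$ and $\sigma:=N^{-\theta}$. It is supported
in a forest $\F$ of $W'$-trees over $K$ with $N_\F\le N$, and every $W'$-tree
$\T$ satisfies
\begin{equation}\label{block}
\sum_{Q\in\T}|I_Q|c(Q)^2\le\sigma^2|I_\T|,\qquad
\sum_{Q\in\T^\ov}|I_Q|c(Q)\le\sigma|I_\T| .
\end{equation}
\end{definition}

Let $2<s<\infty$ and $\theta>1-1/s$. Fix $0<\beta_0<1/s$ with
$\varepsilon:=\theta+\beta_0-1>0$. Since $\beta_0<1/2$, we have
$\sigma N^{1/2}\le N^{-\varepsilon}$. Throughout this section $c$ is a
$\theta$-block on $K$ and $M\ge10$. The functions $\Phi_Q$ have Fourier support
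in $\gamma_*\omega_Q$ and satisfy $|\Phi_Q|\le c(Q)\tc_{I_Q}^M$. The $\phi_P$ are
wave packets of order $M$, indexed by a finite set $\PP$. For $P\in\PP$ define
\[
b(P):=\Big|\sum_{\ell_Q<\ell_P}\langle\Phi_Q,\phi_P\rangle\Big|,\qquad
v(P):=\Big|\sum_{\ell_Q\ge\ell_P}\langle\Phi_Q,\phi_P\rangle\Big|,\qquad
g:=\sum_Q\Phi_Q ,
\]
and let $b=v=0$ off $\PP$. Then $b\le a_g+v$.

\begin{lemma}\label{synth}
$\|g\|_s\lesssim N^{-\varepsilon}|K|^{1/s}$.
\end{lemma}

\begin{proof}
Let $\|h\|_{s'}=1$. Apply Proposition \ref{single}(3) to $h$ and the wave packets
$\Phi_Q/(|I_Q|c(Q))$, with window $W'$. It gives $\beta_0$-atoms $a_\nu$ on
intervals $K_\nu$, with parameters $N_\nu$, such that
\[
|\langle g,h\rangle|\le\sum_\nu\lambda_\nu\sum_Q|I_Q|c(Q)a_\nu(Q),\qquad
\Big\|\sum_\nu\lambda_\nu1_{K_\nu}\Big\|_{s'}\lesssim1 .
\]
On one tree $\T$ the inner sum is at most $2\sigma N_\nu^{-\beta_0}|I_\T|$. This
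follows from \eqref{block}, using Cauchy--Schwarz on $\T^\lac$ and the supremum
of $a_\nu$ on $\T^\ov$. The product $ca_\nu$ is supported in a forest over
$K\cap K_\nu$ with counting function at most $\min(N,N_\nu)$. So the inner sum is
at most
\[
2\sigma N_\nu^{-\beta_0}\min(N,N_\nu)|K\cap K_\nu|
\le2\sigma N^{1-\beta_0}|K\cap K_\nu|=2N^{-\varepsilon}|K\cap K_\nu| .
\]
Now sum in $\nu$ and use H\"older's inequality on $K$.
\end{proof}

\begin{lemma}\label{vsize}
$\size(v)\lesssim\sigma$.
\end{lemma}

\begin{proof}
Fix a $W$-tree $\T=\T(I,\xi)$ and put
\[
h:=\sum_{|I_Q|\le|I|,\ |u_\xi(Q)|\le2\rho}\Phi_Q,\qquad
c':=c\,1_{\{Q:\,u_\xi(Q)\in W'\}} .
\]
Let $P\in\PP\cap\T^\lac$. Then $\dist(\omega_P,\xi)\ge3\rho\ell_P$, so the terms
of $h$ with $\ell_Q<\ell_P$ are orthogonal to $\phi_P$. Conversely, consider a
nonzero term of $v(P)$ which does not come from $h$. It has
$\ell_P\le\ell_Q<C_W\ell_P$ by \eqref{core}, and
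$u_\xi(Q)\in W+[-2\rho,2\rho]\subset W'$. By \eqref{conv},
\[
v(P)\le a_h(P)+CR_Lc'(P),\qquad L:=2\rho C_W .
\]
The first inequality in \eqref{block} says that $\|c'\|_\CC\le\sigma$, so Lemma
\ref{rem} controls the last term. By \eqref{treeL2}, it remains to show that
$\|h/w_I\|_2^2\lesssim\sigma^2|I|$.

For dyadic $J$ with $|J|\le|I|$, let $e_J$ be $w_I(x_J)^{-1}$ times the sum of
$c(Q)$ over the $Q$ with $I_Q=J$ and $|u_\xi(Q)|\le2\rho$. Then
$|h|/w_I\lesssim\sum_Je_J\tc_J^2$. The second inequality in \eqref{block} gives
$\sum_{J\subset J_0}|J|e_J\le\sigma|J_0|$ for all dyadic $J_0$. Applied on the
translates of $I$, it also gives $\sum_J|J|e_J\lesssim\sigma|I|$. Therefore
\[
\|h/w_I\|_2^2\lesssim\sum_Je_J\sum_{|J'|\le|J|}|J'|e_{J'}\inf_{J'}\tc_J^2
\lesssim\sigma\sum_J|J|e_J\lesssim\sigma^2|I| .\qedhere
\]
\end{proof}

\begin{proposition}\label{key}
Let $0<\beta<1/2$ and $M_1\ge0$, and let
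$M\ge M_1+10+(M_1+1)/\varepsilon$. Then, for $\beta$-atoms with window $W$,
\[
b+1_\PP Rc\prec H\qquad\text{with}\qquad
\|\tc_K^{-M_1}H\|_s\lesssim|K|^{1/s}.
\]
\end{proposition}

\begin{proof}
Summing \eqref{block} over the forest gives $\|c\|_\CC\le\sigma N^{1/2}\le1$.
Also $Rc$ is supported over $K$. So Lemma \ref{rem} and Proposition
\ref{single}(2) dispose of $1_\PP Rc$.

Next we locate the support of $b$. Suppose that $Q\in\T\in\F$, $\ell_Q<\ell_P$
and $\omega_Q\cap\omega_P\ne\emptyset$. Then $\ell_Q\le\ell_P/2$, so
\[
u_{\xi_\T}(P)\in\tfrac12W'+[-2\rho,2\rho]\subset W,\qquad|I_P|<|I_\T| .
\]
Thus $P$ belongs to exactly one of the $W$-trees
$\T_\nu:=\T(I_\T+\nu|I_\T|,\xi_\T)$, $\nu\in\Z$. The counting function
$n_\nu:=\sum_{\T\in\F}1_{I_\T+\nu|I_\T|}$ is supported in $(2|\nu|+1)K$. Since
$\int n_\nu|h|\lesssim(1+|\nu|)\int N_\F\,\MM h$, duality gives
\begin{equation}\label{shift}
\|n_\nu\|_q\lesssim(1+|\nu|)N|K|^{1/q}\qquad(1<q<\infty).
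\end{equation}
Let $D:=\lceil N^{\varepsilon/(M_1+1)}\rceil$, and let $\mathcal N$ be the union
of the trees $\T_\nu$ with $\T\in\F$ and $|\nu|\le D$.

\emph{Tiles in $\mathcal N$.} Here we use $b\le a_g+v$. These tiles lie over the
intervals $K+\nu|K|$ with $|\nu|\le D$. By Proposition \ref{single}(3) and Lemma
\ref{synth}, $a_g1_{\mathcal N}\prec H_1$, where $H_1$ is supported in $(2D+1)K$
and $\|H_1\|_s\lesssim N^{-\varepsilon}|K|^{1/s}$. By Lemmas \ref{forest} and
\ref{vsize},
\[
v1_{\mathcal N}\prec H_2:=C\sigma\Big(\sum_{|\nu|\le D}n_\nu\Big)^{1/2}.
\]
The function $H_2$ is also supported in $(2D+1)K$, and \eqref{shift} with $q=s/2$
gives $\|H_2\|_s\lesssim DN^{-\varepsilon}|K|^{1/s}$. On $(2D+1)K$ the weight
$\tc_K^{-M_1}$ is $O(D^{M_1})$. Since $D^{M_1+1}\lesssim N^\varepsilon$, both
$H_1$ and $H_2$ satisfy the required bound.

\emph{Tiles outside $\mathcal N$.} On these tiles, \eqref{conv} gives
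$b\lesssim\sum_{\T\in\F}\sum_{|\nu|>D}y_{\T,\nu}$, where
\[
y_{\T,\nu}(P):=1_{\T_\nu}(P)
\sum_{Q\in\T,\ \ell_Q<\ell_P,\ \omega_Q\cap\omega_P\ne\emptyset}
\ \inf_{I_P}\tc_{I_Q}^M .
\]
Let $\T'$ be any $W$-tree and let $x\in\R$. If $P\in(\T')^\lac$ and $Q$ occurs in
the sum, then
$2\rho\ell_P\le|\eta_Q-\xi_{\T'}|\le(\|W\|+2\rho)\ell_P$. So a given $Q$ occurs
for only $O(1)$ tiles $P\in(\T')^\lac$ with $x\in I_P$. As $|\nu|\ge2$, it
follows that
\[
\sum_{P\in(\T')^\lac,\ x\in I_P}y_{\T,\nu}(P)\lesssim
1_{I_\T+\nu|I_\T|}(x)\sum_{Q\in\T}\tc_{I_Q}(x)^M\lesssim|\nu|^{-M}.
\]
Squaring and integrating over $I_{\T'}$, we get
$\size(y_{\T,\nu})\lesssim|\nu|^{-M}$. Thus $y_{\T,\nu}$ is $O(|\nu|^{-M})$ times
an atom on $I_\T+\nu|I_\T|$ whose forest is a single tree. This part of $b$ is
therefore $\prec H_3:=C\sum_{|\nu|>D}|\nu|^{-M}n_\nu$. By \eqref{shift} and the
choice of $M$,
\[
\|\tc_K^{-M_1}H_3\|_s\lesssim ND^{M_1+2-M}|K|^{1/s}\lesssim|K|^{1/s}.\qedhere
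\]
\end{proof}

\section{Proof of Theorem \ref{emb}}

We use induction on $|S|$. For $S=\{j\}$ take $d=10$. Choose an almost extremal
bump and point for each $P\in\PP$, as in the proof of Proposition \ref{model}.
Then $a_S^d1_\PP\lesssim a_f$ for $f=f_j(\gamma_j\,\cdot)$ and suitable wave
packets with $\gamma_*=\gamma_j$. If $p_j<\infty$, the theorem follows from
Proposition \ref{single}(3). If $p_j=\infty$, we record instead what Proposition
\ref{single}(1) gives with $q=2$. For $\beta<1/2$, any window, and any finite
$\PP$ over $K$,
\begin{equation}\label{infty}
a_{\{j\}}^{10}1_\PP\prec G\qquad\text{with $G$ adapted to }K .
\end{equation}

Now let $|S|\ge2$. For each $\tau\in\mathcal Z$, Lemma \ref{two} shows that the
clusters $S_1,\dots,S_r$ are proper subsets of $S$. By \eqref{range}, each of
them either has $p_{S_i}<\infty$ or is a singleton with exponent $\infty$.

\medskip
\emph{Step 1: choice of parameters.} We claim that
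\begin{equation}\label{exponents}
\sum_{i=1}^r\beta^*(S_i)>\max\Big(\frac12,\,1-\frac1{p_S}\Big).
\end{equation}
All the terms are positive and $r\ge2$. If some term equals $1/2$, the sum
exceeds $1/2$. Otherwise every cluster is a singleton $\{j\}$ with
$\beta^*(\{j\})=1/p_j'$. Taking $A\in\HH$ with $A\subset S$, we see from
\eqref{range} that the sum is at least $|A|-1/p_A>1/2$.

For the second bound, if some term is less than $1/2$, then it equals
$1-1/p_j\ge1-1/p_S$ for some $j\in S$, and there is another positive term.
Otherwise the sum is at least $1$, which exceeds $1-1/p_S$. This proves
\eqref{exponents}.

Hence we can choose $0<\beta_i<\beta^*(S_i)$ and $\max(2,p_S)<s<\infty$ with
$\theta:=\sum_i\beta_i>1-1/s$. Let $d_i$ and $B_i$ be given by the inductive
hypothesis for $(S_i,\beta_i)$. For the singletons with exponent $\infty$ take
$d_i=10$ and $B_i=8\rho$. Put $M_1:=s/p_S$. Choose $M$ as in Proposition
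\ref{key}, and then $d$ as in Proposition \ref{model}, large enough for all
$\tau\in\mathcal Z$. Choose $B$ so large that, whenever $W\supset[-B,B]$, every
$W'+t_i$ is a window containing $[-B_i,B_i]$.

Given $\PP$, let $\QQ$, $\phi_P$ and $\Phi_Q^\tau$ come from Proposition
\ref{model}. It suffices to estimate the term belonging to one $\tau$.

\medskip
\emph{Step 2: products of atoms are blocks.} Let $a_i$ be a $\beta_i$-atom on
$K_i$ for the window $W'+t_i$, with parameter $N_i$. We claim that
\[
c(Q):=1_\QQ(Q)\prod_{i=1}^ra_i(Q+t_i)
\]
is a bounded multiple of a $\theta$-block on $K:=\bigcap_iK_i$. If $K$ is empty,
then $c=0$.

A tile $Q$ belongs to a $W'$-tree exactly when $Q+t_i$ belongs to the
$(W'+t_i)$-tree with the same top and frequency. So $c$ is supported in a forest
over $K$ with counting function at most $N:=\min_iN_i$. Also
$\prod_i\size(a_i)\le N^{-\theta}$. Now let $Q$ lie in a $W'$-tree $\T$, and
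apply Lemma \ref{two} with $u=u_{\xi_\T}(Q)$. At least one of the tiles $Q+t_i$
is in the lacunary part of its tree, and at least two are if $Q\in\T^\ov$. We sum
one lacunary factor in $\ell^2$, or two of them by Cauchy--Schwarz, and bound the
other factors by their suprema. This gives the two inequalities in \eqref{block},
up to a constant.

\medskip
\emph{Step 3: decomposition of $c_\tau$.} Apply the inductive hypothesis, with
window $W'+t_i$ and tile set $\QQ+t_i$, to each factor of \eqref{ctau} with
$p_{S_i}<\infty$. There is at least one such factor, since $p_S<\infty$. Multiply
out the atomic majorants. We obtain a sum of products of atoms, with coefficients
$\lambda_\nu$, supported over the intersections $K_\nu$ of their intervals. The
function $\sum_\nu\lambda_\nu1_{K_\nu}$ is at most the product of the individual
majorants, so its $L^{p_S}$ norm is $O(1)$ by H\"older's inequality.

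If some factors have exponent $\infty$, apply \eqref{infty} to them over each
$K_\nu$ and multiply out again. This replaces $1_{K_\nu}$ by a product of
functions adapted to $K_\nu$. Such a product is again adapted, so Lemma \ref{mol}
preserves the $L^{p_S}$ bound. After relabelling, Step 2 gives $\theta$-blocks
$c_\nu$ on intervals $K_\nu$ with
\[
c_\tau1_\QQ\le\sum_\nu\lambda_\nu c_\nu,\qquad
\Big\|\sum_\nu\lambda_\nu1_{K_\nu}\Big\|_{p_S}\lesssim1 .
\]

\medskip
\emph{Step 4: summation.} For $Q\in\QQ$ with $c_\tau(Q)>0$, write
\[
\Phi_Q^\tau=\sum_\nu\lambda_\nu\Phi_{Q,\nu},\qquad
\Phi_{Q,\nu}:=\frac{c_\nu(Q)}{\sum_\mu\lambda_\mu c_\mu(Q)}\,\Phi_Q^\tau ,
\]
and put $\Phi_{Q,\nu}:=0$ for all other $Q$. Then
$|\Phi_{Q,\nu}|\le c_\nu(Q)\tc_{I_Q}^M$. Apply Proposition \ref{key} to $c_\nu$
and $(\Phi_{Q,\nu})_Q$, and call the resulting majorant $H_\nu$. By the triangle
inequality, the $\tau$-term in Proposition \ref{model} is
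$\prec\sum_\nu\lambda_\nu H_\nu$. Since $M_1=s/p_S$, Lemma \ref{mol} gives
\[
\Big\|\sum_\nu\lambda_\nu H_\nu\Big\|_{p_S}\lesssim
\Big\|\sum_\nu\lambda_\nu1_{K_\nu}\Big\|_{p_S}\lesssim1 .
\]
This proves Theorem \ref{emb}, and with it the sufficiency in Theorem \ref{main}.
Only finitely many derivatives of the symbols were used. \qed

\section{Necessity of the Range}\label{nec}

Suppose that \eqref{range} fails for some $A\in\HH$, which we relabel as
$\{1,\dots,k\}$. Take all the other symbols equal to $1$. Then \eqref{op} equals
$F(x)\prod_{j>k}f_j(\gamma_jx)$, where $F$ is the output of the $k$-linear
operator with symbol $m_A$.

If \eqref{op} is bounded, then
\begin{equation}\label{sub}
\|F\|_{p_A}\lesssim\prod_{j\le k}\|f_j\|_{p_j}.
\end{equation}
Indeed, by mollification the bound extends to bounded, compactly supported $f_j$
for $j>k$. If $p_A<\infty$, take $f_j(\gamma_j\,\cdot)=|F|^{p_A/p_j}1_I$ with $I$
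a long interval. If $p_A=\infty$, take $f_j(\gamma_j\,\cdot)=1_I$ with $I$ a
short interval and use the continuity of $F$. We now choose $m_A$ so that
\eqref{sub} fails.

\medskip
\emph{Case 1: $p_A=\infty$.} Let
$m_A(\xi):=(\xi_1-\xi_2)/\dist(\xi,\Gamma_A)$. For $2\le j\le k$ take
$f_j=\varphi(\delta\,\cdot)$, where $\varphi$ is a Schwartz function with
$\varphi(0)=1$. As $\delta\to0$, $F$ tends pointwise to a nonzero multiple of the
Hilbert transform of $f_1$, evaluated at $\gamma_1x$. The Hilbert transform is
not bounded in the $L^\infty$ norm, so \eqref{sub} fails.

\medskip
\emph{Case 2: $1/p_A\ge k-1/2$.} We use random signs as in \cite{L,CDO}, but at
many scales, so as to include the case of equality. Write $q:=p_A$, and let
$\chi_0\ge0$ be smooth, nonzero and supported in $[-1/10,1/10]$. For $X$ a power
of $4$ and signs $\epsilon_{\ell,\nu}$, put
\[
m^X(\xi):=\sum_{\ell\in\{1,2,4,\dots,X\}}\ \sum_{0\le\nu<X/\ell}
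\epsilon_{\ell,\nu}\,\chi_0\Big(\frac{\xi_1}\ell-\nu-1\Big)
\prod_{j=2}^k\chi_0\Big(\frac{\xi_j}\ell-\nu\Big).
\]
The terms have disjoint supports in $[-2X,2X]^k$, at distance $\sim\ell$ from
$\Gamma_A$. So $m^X$ satisfies \eqref{mikhlin} uniformly.

Take a smooth $\psi$ which equals $1$ on $[-2,2]$ and is supported in $[-3,3]$,
and let $\widehat{f_j}:=\psi(\cdot/X)$ for $j\le k$. Then
$\prod_{j\le k}\|f_j\|_{p_j}^q\sim X^{kq-1}$. Each of the $X/\ell$ terms of scale
$\ell$ contributes to $F$ a function of modulus $\gtrsim\ell^k$ on
$|x|\le\delta/\ell$, for a small constant $\delta$. Khintchine's inequality on
the disjoint sets $\delta/(2\ell)<|x|\le\delta/\ell$ shows that, for some choice
of signs,
\[
\|F\|_q^q\gtrsim\sum_\ell\frac1\ell\Big(\big(X/\ell\big)^{1/2}\ell^k\Big)^q
=X^{kq-1}\sum_\ell(X/\ell)^{1-q(k-1/2)}\ge X^{kq-1}\log_2X .
\]
Finally, let $m_A:=\sum_Xm^X(\cdot-10X\vec1)$. The cubes $[7X,13X]^k$ are
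disjoint, so $m_A\in\mathfrak M_A$. Testing on the functions
$e^{2\pi i\,10Xx}f_j(x)$ isolates the $X$-th summand, and \eqref{sub} fails as
$X\to\infty$. This completes the proof of Theorems \ref{main} and \ref{chain}.
\qed

\begin{thebibliography}{99}

\bibitem{BBL} C. Benea, F. Bernicot and V. Lie, \emph{On a hybrid trilinear
Hilbert transform}, arXiv:2611.02167.

\bibitem{BM} C. Benea and C. Muscalu, \emph{Sparse domination via the helicoidal
method}, arXiv:1707.05484.

\bibitem{CMS} R. Coifman, Y. Meyer and E. M. Stein, \emph{Some new function
spaces and their applications to harmonic analysis}, J. Funct. Anal. 62 (1985).

\bibitem{CDO} A. Culiuc, F. Di Plinio and Y. Ou, \emph{Domination of multilinear
singular integrals by positive sparse forms}, J. London Math. Soc. 98 (2018).

\bibitem{DP} F. Di Plinio, \emph{The critical line for modulation invariant
bilinear multipliers}, arXiv:2611.02768.

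\bibitem{DO} F. Di Plinio and Y. Ou, \emph{A modulation invariant Carleson
embedding theorem outside local $L^2$}, J. Anal. Math. 135 (2018).

\bibitem{DMT} Y. Do, C. Muscalu and C. Thiele, \emph{Variational estimates for
the bilinear iterated Fourier integral}, arXiv:1605.00574.

\bibitem{DT} Y. Do and C. Thiele, \emph{$L^p$ theory for outer measures and two
themes of Lennart Carleson united}, Bull. Amer. Math. Soc. 52 (2015).

\bibitem{GN} J. Gilbert and A. Nahmod, \emph{Bilinear operators with non-smooth
symbol, I}, J. Fourier Anal. Appl. 7 (2001).

\bibitem{GK} L. Grafakos and N. Kalton, \emph{Multilinear Calder\'on--Zygmund
operators on Hardy spaces}, Collect. Math. 52 (2001).

\bibitem{Hu} B. Hu, \emph{Weak $L^{2/3}$ bounds for the bilinear Hilbert
transform}, arXiv:2611.13598.

\bibitem{J} J. Jung, \emph{Iterated trilinear Fourier integrals with arbitrary
symbols}, arXiv:1311.1574.

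\bibitem{K} R. Kesler, \emph{$L^p$ estimates for semi-degenerate simplex
multipliers}, arXiv:1609.05964.

\bibitem{L} M. Lacey, \emph{The bilinear maximal functions map into $L^p$ for
$2/3<p\le1$}, Ann. of Math. 151 (2000).

\bibitem{LT1} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear
Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997).

\bibitem{LT2} M. Lacey and C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of
Math. 149 (1999).

\bibitem{MTT1} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear operators
given by singular multipliers}, J. Amer. Math. Soc. 15 (2002).

\bibitem{MTT2} C. Muscalu, T. Tao and C. Thiele, \emph{$L^p$ estimates for the
biest. I. The Walsh case; II. The Fourier case}, Math. Ann. 329 (2004).

\bibitem{MTT3} C. Muscalu, T. Tao and C. Thiele, \emph{A counterexample to a
multilinear endpoint question of Christ and Kiselev}, Math. Res. Lett. 10 (2003).

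\bibitem{MTT4} C. Muscalu, T. Tao and C. Thiele, \emph{Multi-linear multipliers
associated to simplexes of arbitrary length}, arXiv:0712.2420.

\bibitem{U} G. Uraltsev, \emph{Variational Carleson embeddings into the upper
3-space}, arXiv:1610.07657.

\end{thebibliography}
\end{document}
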